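# Almost sure local well-posedness of quasilinear hyperbolic equations below the deterministic thresholds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every quasilinear symmetrizable hyperbolic system on $\mathbb T^d$ almost surely has a unique classical local solution for Gaussian data of Sobolev regularity $s>1+d/4$. The general deterministic theory requires $s>1+d/2$. For the three-dimensional compressible Euler equations, with vorticity and entropy, we reach $s>7/4$, although these equations are ill-posed in $H^2$. For scalar quasilinear wave equations we go below the scaling exponent in every dimension $d\ge3$.

## 1. Introduction

### 1.1. The problem

Let $d\ge2$, let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, and let $\mathcal U\subset\mathbb R^m$ be open. We write $\nabla$ for the spatial gradient and $\partial$ for the space-time gradient, and we sum over repeated indices. Consider

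$$\partial_tu+A^j(u)\partial_ju=F(u),\qquad u(0)=f. \tag{1}$$

Here $A^j$ and $F$ are smooth on $\mathcal U$. We assume that there is a smooth symmetric positive definite matrix $S(u)$ for which every $SA^j$ is symmetric.

A special case is the scalar wave equation

$$h^{\alpha\beta}(\phi,\partial\phi)\,\partial_\alpha\partial_\beta\phi=q(\phi,\partial\phi), \tag{2}$$

where $h,q$ are smooth, $h$ is symmetric, $h^{00}=-1$, and $(h^{ij})_{1\le i,j\le d}$ is positive definite. For $u=(u_\phi,u_0,\dots,u_d)=(\phi,\partial\phi)$ it reads

$$\partial_tu_\phi=u_0,\qquad \partial_tu_0-2h^{0j}\partial_ju_0-h^{ij}\partial_ju_i=-q,\qquad \partial_tu_i=\partial_iu_0. \tag{3}$$

This has the form (1) with $S=\operatorname{diag}(1,1,(h^{ij}))$, and it propagates the constraints $u_i=\partial_iu_\phi$. All Sobolev exponents below refer to $u$. The scaling exponent is $d/2$.

Since the work of Bourgain [6] and Burq–Tzvetkov [10], it has been known that semilinear equations can be solved for random data at regularities where they are ill-posed. We ask whether the same is true for (1) and (2).

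### 1.2. Previous results

*Deterministic theory.*

- System (1) is locally well-posed in $H^s$ for $s>1+d/2$ (Kato [17]; see Majda [22]).
- For (2), after work of Bahouri–Chemin [5], Tataru [27] and Klainerman–Rodnianski [18], Smith and Tataru [26] reached $s>7/4$ for $d=2$ and $s>(d+1)/2$ for $d=3,4,5$. This is sharp for $d=3$ (Lindblad [21]) and $d=2$ (Ohlmann [25]).
- For the minimal surface equation, which has a null structure, Ai–Ifrim–Tataru [1] reached $s>11/8$ for $d=2$ and $s>d/2+1/4$ for $d\ge3$. Moschidis–Rodnianski [23] reached $s>5/3$ for $d=3$.
- The results for compressible Euler in [4, 14, 28, 29] do not go below the Smith–Tataru exponents, and they impose separate regularity assumptions on the vorticity. An–Chen–Yin [2, 3] proved ill-posedness by instantaneous shock formation, in $H^2$ for $d=3$ and below $H^{7/4}$ for $d=2$.

All of these well-posedness results lie above scaling.

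*Random data.* The strongest methods, including those of Bringmann [9], Deng–Nahmod–Yue [13] and Camps–Gassot–Ibrahim [11], treat equations whose principal part does not depend on the solution. See Oh–Tzvetkov [24] for a recent account. Random data have extra Hölder regularity, but this alone does not help in (1): for $d\ge2$, even constant-coefficient systems are ill-posed in $L^p$, $p\neq2$, unless the $A^j$ commute (Brenner [8]). I know of no earlier random data result below the deterministic thresholds for general systems (1), for (2), or for compressible Euler.

### 1.3. The new result

Throughout, $M$ and $N$ are dyadic integers. The data are

$$f=f_*+\sum_{N\ge1}B_Ng_N,\qquad \|B_Ng\|_{L^2}\le C_0N^{-s-d/2}|g|. \tag{4}$$

Here $f_*$ is smooth and deterministic, and the $g_N$ are independent standard Gaussian vectors in finite-dimensional Euclidean spaces. Each $B_N$ is a linear map into the $\mathbb R^m$-valued trigonometric polynomials with frequencies $|k|\le N$. For (3), we require $f_*$ and the ranges of the $B_N$ to satisfy the constraints.

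The standard example has components

$$\sum_{k\in\mathbb Z^d}(1+|k|)^{-s-d/2}\gamma_ke^{ik\cdot x}, \tag{5}$$

where the $\gamma_k$ are standard complex Gaussians, independent except that $\gamma_{-k}=\overline{\gamma_k}$. Almost surely this field belongs to $H^\sigma$ for all $\sigma<s$, but not to $H^s$. For (2), take $\phi(0)$ and $\partial_t\phi(0)$ of the form (5) with exponents $s+1$ and $s$.

Let $f_N=f_*+\sum_{M\le N}B_Mg_M$, and let $u^{(N)}$ be the smooth solution with data $f_N$. On $[0,T]\times\mathbb T^d$ put

$$\|w\|_T=\|w\|_{L^\infty_{t,x}}+\|\nabla w\|_{L^p_tL^\infty_x}.$$

**Theorem.** *Assume one of the following.*

* **(A)** *The system (1) is arbitrary, $s>1+\frac d4$, and $p=\infty$.*
* **(B)** *The system is (3), $p=2$, and $s>\frac d4+\frac{17}{24}$ if $d\ge3$, or $s>\frac{65}{48}$ if $d=2$.*

*Then (i) and (ii) hold almost surely on the event $f(\mathbb T^d)\subset\mathcal U$.*

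*(i) There is a maximal $T^*>0$ and a continuous $\mathcal U$-valued solution $u$ of (1) on $[0,T^*)$ with $\|u\|_T<\infty$ for all $T<T^*$. It is unique among continuous $\mathcal U$-valued solutions with $\nabla u\in L^1_tL^\infty_x$.*

*(ii) For each $T<T^*$, the solutions $u^{(N)}$ exist on $[0,T]$ for large $N$. They converge to $u$ in $\|\cdot\|_T$ and in $C([0,T];H^\sigma)$ for every $\sigma<s$. In case (A), $u$ is $C^1$ in $(t,x)$.*

*The solution is also stable in the following sense.*

*(iii) Let $f^n$ be data of the form (4) with the same $g_N$ and $C_0$. Suppose that $f^n_*\to f_*$ in $C^\infty$ and $B^n_N\to B_N$ for each $N$. Then for every $T>0$, on the event $\{T<T^*\}$, the corresponding solutions exist on $[0,T]$ outside a set of probability $o(1)$, and they converge to $u$ in $\|\cdot\|_T$ in probability.*

Part (iii) covers Fourier truncation, mollification, and sending the amplitude of the noise to zero. The exponents compare as follows.

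| | $d=2$ | $d=3$ | $d=4$ |
|---|---|---|---|
| General systems, deterministic | $2$ | $5/2$ | $3$ |
| **General systems, case (A)** | $3/2$ | $7/4$ | $2$ |
| Wave equations, Smith–Tataru | $7/4$ | $2$ | $5/2$ |
| **Wave equations, case (B)** | $65/48$ | $35/24$ | $41/24$ |
| Scaling | $1$ | $3/2$ | $2$ |

Case (A) goes below scaling for $d\ge5$, and case (B) does so for $d\ge3$. I do not claim that these exponents are optimal.

**Example.** For an ideal gas with pressure $\Pi=\rho^\gamma e^{\mathsf s}$ and velocity $V$, put $D_t=\partial_t+V\cdot\nabla$. The Euler equations are

$$D_t\log\Pi+\gamma\operatorname{div}V=0,\qquad D_tV+\tfrac{\Pi}{\rho}\nabla\log\Pi=0,\qquad D_t\mathsf s=0.$$

They have the form (1) with $\mathcal U=\mathbb R^{d+2}$ and $S=\operatorname{diag}(1/\gamma,(\rho/\Pi)I,1)$. So if $d=3$ and $(\log\Pi,V,\mathsf s)$ is initially given by (5) with $s>7/4$, a classical solution exists almost surely.

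### 1.4. The idea

Chanillo, Czubak, Mendelson, Nahmod and Staffilani [12] studied a derivative wave equation with no nonlinear smoothing. They regarded each Picard iterate as a function of the random coefficients. They then combined square-root cancellation in those coefficients with Bernstein's inequality, and gained the integrability needed by the plain energy estimate. No dispersion was used. Their bounds grow factorially with the order, so they do not produce a solution.

We apply the same combination to the exact solution, one block $g_N$ at a time. The energy estimate shows that the solution is an $L^2$-valued Lipschitz function of $g_N$, with constant $N^{-s-d/2}$. By Bernstein's inequality, its gradient at a point has Lipschitz constant about $N^{1-s}$. Gaussian concentration supplies the square-root cancellation, with no expansion and no factorials.

This controls the fluctuation of the solution about its mean. The mean solves (1) up to a Reynolds stress of size $N^{1-2s}$. That is small enough to pay the full Bernstein loss $N^{1+d/2}$ when $s>1+d/4$.

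Several ingredients come from elsewhere. Conditioning on lower frequencies is used in [7, 9, 13]. Functional inequalities replace explicit expansions in [15, 20]. Section 4 is an analogue of velocity averaging [16], and it freezes coefficients at scale $N^{-1/2}$ in the spirit of [5].

## 2. Standard tools

For $K\ge1$, let $\mathcal U_K$ be the compact set of $y$ with $|y|\le K$ and $\operatorname{dist}(y,\mathcal U^c)\ge1/K$. A continuous function $u$ is **$K$-controlled on $[0,T]$** if $T\le K$, its values lie in $\mathcal U_K$, and $\|\nabla u\|_{L^p_tL^\infty_x}\le K$. If also $\|w\|_T\le1/(2K)$, then $u+w$ is $2K$-controlled.

Implicit constants may depend on $K$. Near $\mathcal U_K$ the coefficients agree with functions in $C_c^\infty(\mathbb R^m)$, so Taylor estimates do not require $\mathcal U$ to be convex.

**(F1) Smooth solutions** [22, Ch. 2]. Smooth $\mathcal U$-valued data have a unique maximal smooth solution, which depends continuously on the data. It can be continued as long as it remains $K$-controlled. On such an interval,

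$$\|\partial^\alpha u\|_{L^\infty_tL^2_x}\lesssim_\alpha1+\|u(0)\|_{H^{|\alpha|}}$$

for every space-time multi-index $\alpha$. For spatial derivatives this is the usual tame energy estimate. Time derivatives are reduced to it by the equation and the Gagliardo–Nirenberg inequalities.

**(F2) Stability in $L^2$.** Let $u,\tilde u$ be $K$-controlled. Suppose that $u$ solves (1) and that $\tilde u$ solves it with an additional source $R$. Then

$$\|\tilde u-u\|_{L^\infty_tL^2_x}\lesssim\|\tilde u(0)-u(0)\|_{L^2}+\|R\|_{L^1_tL^2_x}.$$

Indeed, $w=\tilde u-u$ satisfies $\partial_tw+A^j(u)\partial_jw=R+O((1+|\nabla\tilde u|)|w|)$. Multiply by $S(u)w$, integrate, and apply Gronwall's inequality. Only $L^1_tL^\infty_x$ bounds on the gradients are needed, so this also proves the uniqueness in (i).

**(F3) Concentration.** Let $g$ be a standard Gaussian vector in $\mathbb R^n$, and let $\Phi$ be a real $L$-Lipschitz function on a Borel set $G\subset\mathbb R^n$. Then there is a number $c$ such that

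$$\mathbb P\big(g\in G,\ |\Phi(g)-c|>\lambda L\big)\le2e^{-\lambda^2/2},\qquad \mathbb E\big[1_G|\Phi-c|^2\big]\le L^2 .$$

To see this, extend $\Phi$ to $\mathbb R^n$ by $\inf_{g'\in G}(\Phi(g')+L|g-g'|)$. Then apply the Gaussian concentration and Poincaré inequalities [19] to the extension.

**(F4) Strichartz estimate** (Tataru [27]; used only in case (B)). Set $\ell=5/6$ if $d=2$, and $\ell=d/2-1/3$ if $d\ge3$. Let $h(t,x)$ be smooth, symmetric and bounded on $[0,T]\times\mathbb T^d$, with $T\le K$. Assume that $h^{00}=-1$, that $(h^{ij})$ is uniformly positive definite, and that $\|\partial h\|_{L^1_tL^\infty_x}\lesssim1$. Then for every $\ell'>\ell$,

$$\|(1-\Delta)^{-\ell'/2}\partial\psi\|_{L^2_tL^\infty_x}\lesssim\|(\psi,\partial\psi)\|_{L^\infty_tL^2_x}+\|h^{\alpha\beta}\partial_\alpha\partial_\beta\psi\|_{L^1_tL^2_x}.$$

This is the estimate with a loss of $1/6$ of a derivative ($1/12$ if $d=2$), transferred to the torus by a partition of unity.

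**The data.** By (4) and Bernstein's inequality, $B_Ng_N(x)$ is a centered Gaussian of variance $O(N^{-2s})$. The supremum of a trigonometric polynomial of degree $N$ is at most twice its maximum on a suitable grid of $O(N^d)$ points. Hence, for $\eta>0$ and large $N$,

$$\mathbb P\big(\|B_Ng_N\|_{L^\infty}+N^{-1}\|\nabla B_Ng_N\|_{L^\infty}>N^{\eta-s}\big)\le e^{-N^\eta}. \tag{6}$$

Since $s>1$, it follows that $f_N\to f$ in $C^1$ almost surely.

## 3. Adding one block

**Proposition 1.** *Assume (A) or (B). There is $\varepsilon=\varepsilon(d,s)>0$ with the following property. Given $K$, $C_0$ and constants $(c_r)_{r\ge0}$, the statement below holds for all sufficiently large $N$, uniformly in $U$, $T$ and $B_N$.*

*Let $U$ be a deterministic smooth $K$-controlled solution on $[0,T]$ with $\|U(0)\|_{H^r}\le c_rN^r$ for all integers $r\ge0$. In case (B), assume that $U$ satisfies the constraints. Let $u^g$ be the solution with data $U(0)+B_Ng$. Then, with probability at least $1-1/N$, the solution $u^g$ exists on $[0,T]$ and $\|u^g-U\|_T\le N^{-\varepsilon}$.*

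**Proof.** Let $\eta>0$ be small in terms of $d$ and $s$, and put $\Lambda=N^{1+\eta}$. We write $X\lessapprox Y$ if $X\le CN^{c\eta}Y$, where $c$ depends only on $d$ and $C$ is independent of $N$. Let $P$ be a smooth spatial Fourier cutoff to $|k|\le2\Lambda$ that equals $1$ for $|k|\le\Lambda$.

For $0\le t\le T$, define

$$G_t=\{g:\ u^g\text{ exists on }[0,t]\text{ and }\|u^g-U\|_t\le1/(2K)\}.$$

This is a Borel set by (F1). For $g\in G_t$, the solution $u^g$ is $2K$-controlled on $[0,t]$. Also $|B_Ng|\le1$, so $\|u^g(0)\|_{H^r}\lesssim N^r$. By (F1), on $[0,t]$,

$$\|\partial^\alpha u^g\|_{L^\infty_tL^2_x}\lesssim_\alpha N^{|\alpha|},\qquad \|(1-P)u^g\|_{L^\infty_tC^1_x}\lesssim_aN^{-a}\quad\text{for all }a. \tag{7}$$

The second bound follows from the first because $\Lambda/N=N^\eta$. Both bounds also hold for $U$.

**Claim.** *If $\mathbb P(G_t)\ge1/2$, there is a Borel set $G\subset G_t$ such that $\mathbb P(G_t\setminus G)\le e^{-N^\eta}$ and $\|u^g-U\|_t\le N^{-\varepsilon}$ for all $g\in G$.*

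We prove the claim in Steps 1–3, where all norms are taken over $[0,t]\times\mathbb T^d$.

*Step 1: the fluctuation.* By (F2), for $g,g'\in G_t$,

$$\|u^g-u^{g'}\|_{L^\infty_tL^2_x}\lesssim N^{-s-d/2}|g-g'|. \tag{8}$$

Fix a space-time point $z$ and $i\in\{0,1\}$. By Bernstein's inequality, each component of $g\mapsto\nabla^iPu^g(z)$ is Lipschitz on $G_t$, with constant

$$C\Lambda^{i+d/2}N^{-s-d/2}\lessapprox N^{i-s}.$$

Apply (F3) with $\lambda=N^\eta$ at each point of a space-time grid of mesh $N^{-s-d-3}$. The number of grid points is polynomial in $N$, so the exceptional sets have total probability at most $e^{-N^\eta}$. Let $G$ be what remains of $G_t$.

By (7), the $C^2_{t,x}$ norm of $Pu^g$ is $O(N^{d+2})$. We may therefore pass from the grid to all points, and then remove $P$ using (7). This gives

$$\|\nabla^i(u^g-u^{g'})\|_{L^\infty_{t,x}}\lessapprox N^{i-s}\qquad(g,g'\in G,\ i=0,1). \tag{9}$$

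*Step 2: the equation for the mean.* Let $\langle\cdot\rangle$ denote expectation conditional on $G$, and note that $\mathbb P(G)\ge1/4$. Put

$$\bar u=\langle u^g\rangle,\qquad v=u^g-\bar u,\qquad w=\bar u-U,\qquad b(t')=1+\|\nabla\bar u(t')\|_{L^\infty}.$$

By convexity $\|w\|_t\le1/(2K)$. So $\bar u$ is $2K$-controlled and $\|b\|_{L^2}\lesssim1$. Also $\bar u$ satisfies (7). By (9),

$$|v|\lessapprox N^{-s},\qquad|\nabla v|\lessapprox N^{1-s}. \tag{10}$$

In particular $|\nabla v|\le1$.

Average (1) and use $\langle v\rangle=0$. We find that $\bar u$ solves (1) with the source

$$R=\langle F(u^g)-F(\bar u)\rangle-\langle A^j(u^g)-A^j(\bar u)\rangle\partial_j\bar u-\big\langle(A^j(u^g)-A^j(\bar u))\partial_jv\big\rangle .$$

Taylor's formula, again with $\langle v\rangle=0$, gives

$$R=-\big\langle((A^j)'(\bar u)v)\,\partial_jv\big\rangle+O\big(b\langle|v|^2\rangle\big). \tag{11}$$

For any unit vector $e$ we have $|\langle e\cdot g\rangle|\le\langle(e\cdot g)^2\rangle^{1/2}\le\mathbb P(G)^{-1/2}\le2$. Hence $w(0)=B_N\langle g\rangle$ is $O(N^{-s-d/2})$ in $L^2$. By (F2),

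$$\|w\|_{L^\infty_tL^2_x}\lesssim N^{-s-d/2}+\|R\|_{L^1_tL^2_x}. \tag{12}$$

*Step 3, case (A).* By (10) and (11), $\|R\|_{L^1_tL^2_x}\lessapprox N^{1-2s}$. Apply Bernstein's inequality to $Pw$ and (7) to $(1-P)w$. Then (12) gives

$$\|w\|_t\lessapprox N^{1-s}+N^{2+d/2-2s}.$$

Together with (10), this yields $\|u^g-U\|_t\lessapprox N^{-\kappa}$ on $G$, where

$$\kappa=\min(s-1,\ 2s-2-d/2)>0.$$

The claim follows with $\varepsilon=\kappa/2$, provided $\eta$ is small.

*Step 3, case (B).* Set $\theta=1/8$ if $d=2$, and $\theta=1/4$ if $d\ge3$. The hypothesis on $s$ says exactly that $2s>2+\ell-\theta$. In Section 4 we deduce from Steps 1 and 2 that

$$\|R\|_{L^1_tL^2_x}\lessapprox N^{1-2s-\theta}. \tag{13}$$

Given this, (12) yields

$$\|w\|_{L^\infty_tL^2_x}\lessapprox\varrho:=N^{-s-d/2}+N^{1-2s-\theta}.$$

The linear equations in (3) and the constraints survive averaging. So $w=(\psi,\partial\psi)$ for a scalar function $\psi$. Subtracting the equations for $\bar u$ and $U$ gives

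$$|h^{\alpha\beta}(U)\partial_\alpha\partial_\beta\psi|\lesssim b|w|+|R|.$$

By (F4) and (7), $\|\nabla\partial\psi\|_{L^2_tL^\infty_x}\lessapprox N^{1+\ell}\varrho$. By Bernstein's inequality and (7), $\|w\|_{L^\infty_{t,x}}\lessapprox N^{d/2}\varrho$.

Since $\ell\le d/2\le1+\ell$, we obtain $\|u^g-U\|_t\lessapprox N^{-\kappa}$ on $G$, where

$$\kappa=\min(s-1,\ 2s-2-\ell+\theta)>0.$$

The claim again follows with $\varepsilon=\kappa/2$.

*Step 4: advancing in time.* Let $g\in G$ and $t\le t'\le\min(t+1,T)$. As long as $g\in G_{t'}$, (7) bounds the $C^2_{t,x}$ norm of $u^g-U$ by $CN^{d+2}$. Therefore

$$\|u^g-U\|_{t'}\le N^{-\varepsilon}+CN^{d+2}(t'-t)^{1/2}.$$

The right side is less than $1/(4K)$ when $t'-t\le N^{-2d-6}$. By continuity and (F1), $G\subset G_{t'}$ for all such $t'$.

By (6), $\mathbb P(G_0)\ge1-e^{-N^\eta}$. We reach $T$ in $O(N^{2d+6})$ steps, each of which loses probability at most $e^{-N^\eta}$. For large $N$ the total loss is below $1/(2N)$, so the hypothesis $\mathbb P(G_t)\ge1/2$ holds at every step. A last application of the claim at $t=T$ proves the proposition. ∎

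## 4. The Reynolds stress for wave equations

We now prove (13), in the setting of Steps 1 and 2. This section is not needed in case (A).

Choose $\tau\sim\Lambda^{-1/2}$ with $2\pi/\tau\in\mathbb N$, and put $\mu=\Lambda^{3/2}$.

### 4.1. Intersections of thickened cones

**Lemma 2.** *Let $\omega(\zeta)=h^{\alpha\beta}(y)\zeta_\alpha\zeta_\beta$, where $y\in\mathcal U_{2K}$ and $\zeta\in\mathbb R^{1+d}$. Let $W=1_{|\zeta|\le\Lambda}(1+|\omega|/\mu)^{-2}$. Then*

$$\sup_\zeta|\zeta|^2(W*W)(\zeta)\lesssim\Lambda^{d+5/2-2\theta}.$$

**Proof.** We may assume $0<|\zeta|\le2\Lambda$. Divide $\mathbb R$ into intervals of length $\mu$, and note that $\sum_{n\in\mathbb Z}(1+|n|)^{-2}<\infty$. It therefore suffices to bound the volume of

$$E=\{|\xi|\le\Lambda:\ \omega(\xi)\in J,\ \omega(\zeta-\xi)\in J'\}$$

uniformly over intervals $J,J'$ of length $\mu$.

The function $\omega(\xi)-\omega(\zeta-\xi)$ is affine in $\xi$. Its gradient $2h\zeta$ has size comparable to $|\zeta|$, because $h$ is uniformly invertible. So $E$ lies in a slab of width $O(\mu/|\zeta|)$.

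The hyperplane $(h\zeta)^\perp$ meets $\{\xi_0=0\}$ in a subspace of dimension at least $d-1$. On this subspace $\omega$ is uniformly positive definite.

If $d\ge3$, choose a 2-plane in the subspace. On each translate of that plane, $\{\omega\in J\}$ is contained in an ellipse or elliptic annulus of area $O(\mu)$. By Fubini's theorem,

$$|E|\lesssim\frac{\mu}{|\zeta|}\,\mu\,\Lambda^{d-2},\qquad\text{so}\qquad|\zeta|^2|E|\lesssim\Lambda^{d+2}.$$

If $d=2$, choose a line instead. On each translate of it, $\{\omega\in J\}$ has length $O(\mu^{1/2})$. Thus $|E|\lesssim(\mu/|\zeta|)\mu^{1/2}\Lambda$, and $|\zeta|^2|E|\lesssim\Lambda^{17/4}$. ∎

### 4.2. Reduction to a covariance

Let $\Xi=\langle v\otimes v\rangle$. Since $v_\alpha=\partial_\alpha v_\phi$, we have

$$2v_\gamma\partial_jv_\beta=\partial_j(v_\beta v_\gamma)+\partial_\beta(v_jv_\gamma)-\partial_\gamma(v_jv_\beta),\qquad v_\phi\partial_jv_\beta=\partial_j(v_\phi v_\beta)-v_jv_\beta .$$

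Thus (11) gives $|R|\lesssim|\partial\Xi|+b\langle|v|^2\rangle$. By (10), it suffices to prove

$$\|\partial\Xi\|_{L^1_tL^2_x}\lessapprox N^{1-2s-\theta}. \tag{14}$$

The equation and (10) give $|\partial u^g|\lesssim b$ on $G$, and hence $|\partial\bar u|\lesssim b$. The equation for $u^g-u^{g'}$ and (9) give $|\partial v|\lessapprox N^{1-s}b$. So $|\partial\Xi|\lessapprox N^{1-2s}b$.

Since $\|b\|_{L^2}\lesssim1$, the times within $2\tau$ of $0$ or $t$ contribute $\lessapprox\tau^{1/2}N^{1-2s}$ to (14). This is acceptable, because $\theta\le1/4$.

Take a partition of unity $\sum_Q\chi_Q^2=1$ on $\mathbb R\times\mathbb T^d$. Here the $Q$ are the cubes of side $2\tau$ centered on $\tau\mathbb Z^{1+d}$, and $\chi_Q\in C_c^\infty(Q)$ satisfies $|\partial^\alpha\chi_Q|\lesssim\tau^{-|\alpha|}$. At the remaining times, only cubes whose time interval $I$ lies in $[0,t]$ contribute. We consider only these cubes, and regard each as a subset of $\mathbb R^{1+d}$.

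Write $Q\sim I$ if $Q$ has time interval $I$. Set $b_I^2=|I|^{-1}\int_Ib^2$. Then

$$b_I\ge1,\qquad\sum_I\tau b_I^2\lesssim1. \tag{15}$$

### 4.3. Differences of solutions concentrate near a cone

Fix $Q\sim I$. Let $h_Q$ be the value of $h(\bar u)$ at the center of $Q$, and let $\omega$ and $W$ be as in Lemma 2 for this matrix.

The oscillation of $\bar u$ on $Q$ is $O(\tau b_I)$. To see this, connect two points by moving in time to an instant where $b\le b_I$, then in space, and then in time again. Since $|v|\le\tau$, it follows that

$$|h(u^g)-h_Q|\lesssim\tau b_I\quad\text{on }Q,\text{ for all }g\in G.$$

Let $\delta=u^g-u^{g'}$ with $g,g'\in G$. Then

$$\partial_\alpha\delta_\phi=\delta_\alpha,\qquad \partial_\alpha\delta_\beta=\partial_\beta\delta_\alpha,\qquad |h^{\alpha\beta}(u^g)\partial_\alpha\delta_\beta|\lesssim b|\delta|.$$

The last relation implies

$$h_Q^{\alpha\beta}\partial_\alpha(\chi_Q\delta_\beta)=\partial_\alpha\big[(h_Q-h(u^g))^{\alpha\beta}\chi_Q\delta_\beta\big]+O\big((\tau^{-1}+b)|\delta|1_Q\big).$$

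Let $D$ be the space-time Fourier transform of $\chi_Q\delta$. Use Plancherel's theorem and $\Lambda\tau\sim\tau^{-1}$. With the norms on the left taken in $L^2(|\zeta|\le\Lambda)$, the three relations give

$$\||\zeta|D_\phi\|+\|\zeta_\alpha D_\beta-\zeta_\beta D_\alpha\|+\|h_Q^{\alpha\beta}\zeta_\alpha D_\beta\|\lesssim\tau^{-1}\|(b_I+b)\delta\|_{L^2(Q)}.$$

We also have $|\omega D_\phi|\lesssim\Lambda|\zeta||D_\phi|$ for $|\zeta|\le\Lambda$, and

$$\omega D_\gamma=\zeta_\gamma h_Q^{\alpha\beta}\zeta_\alpha D_\beta+h_Q^{\alpha\beta}\zeta_\alpha(\zeta_\beta D_\gamma-\zeta_\gamma D_\beta).$$

Since $\Lambda/\tau\sim\mu$, we conclude that

$$\|(1+|\omega|/\mu)D\|_{L^2(|\zeta|\le\Lambda)}\lesssim\|(b_I+b)\delta\|_{L^2(Q)}.$$

Define the random function

$$Z_Q(g)=1_{|\zeta|\le\Lambda}(1+|\omega|/\mu)\,\widehat{\chi_Qv},$$

so that $\langle Z_Q\rangle=0$. Summing the square of the last estimate over $Q\sim I$ gives

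$$\sum_{Q\sim I}\|Z_Q(g)-Z_Q(g')\|_{L^2}^2\lesssim\tau b_I^2\|u^g-u^{g'}\|_{L^\infty_tL^2_x}^2 .$$

Combine this first with (8), and then with (9) and Jensen's inequality. We obtain

$$\operatorname{Lip}_G(Z_Q)^2\lesssim\tau b_I^2N^{-2s-d},\qquad\sum_{Q\sim I}\langle\|Z_Q\|_{L^2}^2\rangle\lessapprox\tau b_I^2N^{-2s}. \tag{16}$$

### 4.4. Proof of (14)

Let $\Gamma_Q(\xi,\xi')=\langle Z_Q(\xi)\otimes Z_Q(\xi')\rangle$. Expand the square using two independent samples $g,g'$ from $G$:

$$\|\Gamma_Q\|_{L^2}^2\le\Big\langle\Big\langle\big|(Z_Q(g),Z_Q(g'))_{L^2}\big|^2\Big\rangle\Big\rangle .$$

For fixed $g'$, the inner product has conditional mean zero in $g$. Its Lipschitz constant is at most $\operatorname{Lip}_G(Z_Q)\|Z_Q(g')\|_{L^2}$. Apply the second inequality in (F3) to its real and imaginary parts, and recall that $\mathbb P(G)\ge1/4$. By (16),

$$\sum_{Q\sim I}\|\Gamma_Q\|_{L^2}^2\lesssim\sum_{Q\sim I}\operatorname{Lip}_G(Z_Q)^2\langle\|Z_Q\|_{L^2}^2\rangle\lessapprox\tau^2b_I^4N^{-4s-d}. \tag{17}$$

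Let $V_Q$ be the part of $\chi_Qv$ with space-time frequencies $|\zeta|\le\Lambda$, so that $\widehat V_Q=W^{1/2}Z_Q$. The Fourier transform of $\langle V_Q\otimes V_Q\rangle$ at $\zeta$ is a constant times

$$\int W(\xi)^{1/2}W(\zeta-\xi)^{1/2}\,\Gamma_Q(\xi,\zeta-\xi)\,d\xi .$$

The Cauchy–Schwarz inequality and Lemma 2 give

$$\|\partial\langle V_Q\otimes V_Q\rangle\|_{L^2}^2\lesssim\Lambda^{d+5/2-2\theta}\|\Gamma_Q\|_{L^2}^2. \tag{18}$$

By (7), $\|\chi_Qv\|_{H^r(\mathbb R^{1+d})}\lesssim N^r$ for all $r$. Hence $\chi_Qv-V_Q$ is $O(N^{-a})$ in each fixed Sobolev norm, for every $a$. We may therefore replace $\langle V_Q\otimes V_Q\rangle$ by $\chi_Q^2\Xi$ in (18), with an error $O(N^{-a})$. There are only polynomially many cubes, so these errors are negligible.

The cubes have bounded overlap, so (17) and (18) yield

$$\Big\|\partial\sum_{Q\sim I}\chi_Q^2\Xi\Big\|_{L^2_{t,x}}\lessapprox\tau b_I^2N^{5/4-2s-\theta}.$$

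Passing to $L^1_tL^2_x$ on $I$ gains a factor $\tau^{1/2}\lesssim N^{-1/4}$. Summing over $I$ with (15) proves (14), and hence (13). ∎

## 5. Proof of the theorem

**Lemma 3.** *For each $K$ and all sufficiently large $M$, there is an event $\Omega_{K,M}$ of probability at least $1-1/M$ on which the following holds for every $T$.*

*If $u^{(M)}$ is $K$-controlled on $[0,T]$, then every $u^{(N)}$ with $N\ge M$ exists and is $2K$-controlled on $[0,T]$. These solutions converge in $\|\cdot\|_T$ to a solution $u$ with data $f$, and $\|u-u^{(M)}\|_T\lesssim M^{-\varepsilon}$.*

*The threshold for $M$ depends on the data only through $s$, $C_0$ and bounds on the Sobolev norms of $f_*$.*

**Proof.** Fix $N>M$, and condition on $g_1,g_2,\dots,g_{N/2}$. If $u^{(N/2)}$ is not $2K$-controlled at time zero, we discard nothing at this scale. Otherwise, let $T_N$ be the largest time up to which it is $2K$-controlled. By (F1), this time is attained, and it is a measurable function of the conditioned variables.

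The function $f_{N/2}$ is bounded by $2K$, and $f_{N/2}-f_*$ has degree at most $N$. Hence $\|f_{N/2}\|_{H^r}\le c_rN^r$ with deterministic constants $c_r$.

Since $g_N$ is independent of the conditioned variables, Proposition 1 applies with $U=u^{(N/2)}$ and with $2K$ in place of $K$. Outside an event of probability at most $1/N$, the solution $u^{(N)}$ exists on $[0,T_N]$ and

$$\|u^{(N)}-u^{(N/2)}\|_{T_N}\le N^{-\varepsilon}.$$

Discard these events for all dyadic $N>M$. Their total probability is at most $1/M$.

Take $M$ so large that $\sum_{N>M}N^{-\varepsilon}\le1/(2K)$. If $u^{(M)}$ is $K$-controlled on $[0,T]$, induction on $N$ shows that $T_N\ge T$ for all $N>M$. The sequence $u^{(N)}$ is then Cauchy in $\|\cdot\|_T$. Convergence in this norm suffices to pass to the limit in (1). ∎

By the Borel–Cantelli lemma, almost surely, for every integer $K$ the event $\Omega_{K,M}$ occurs for all large dyadic $M$.

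**Proof of (i).** We have $f_M\to f$ in $C^1$ and $f(\mathbb T^d)\subset\mathcal U$. So there is an integer $K$ such that, for all large $M$, the values of $f_M$ lie in the interior of $\mathcal U_K$ and $\|\nabla f_M\|_{L^\infty}<K$.

Fix such an $M$ for which $\Omega_{K,M}$ occurs. The smooth solution $u^{(M)}$ is $K$-controlled on some interval $[0,T]$ with $T>0$. Lemma 3 gives a solution with data $f$ on that interval. Uniqueness follows from (F2), and so the maximal solution is well defined.

**Proof of (ii).** Let $T<T^*$, and choose an integer $K$ such that $u$ is $K$-controlled on $[0,T]$. For large $M$, let $T'\le T$ be the largest time up to which $u^{(M)}$ is $4K$-controlled.

By Lemma 3 and uniqueness, $\|u-u^{(M)}\|_{T'}\lesssim M^{-\varepsilon}$. So $u^{(M)}$ is in fact $2K$-controlled on $[0,T']$, and (F1) forces $T'=T$. This proves convergence in $\|\cdot\|_T$. In case (A), it follows that $\nabla u$ is continuous, and then so is $\partial_tu$ by (1).

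For large $N$, (6), (F2) and (F1) give

$$\|u^{(N)}-u^{(N/2)}\|_{L^\infty_tL^2_x}\lesssim N^{\eta-s},\qquad\|u^{(N)}-u^{(N/2)}\|_{L^\infty_tH^r_x}\lesssim N^r.$$

By interpolation, for $0\le\sigma<s$ the $L^\infty_tH^\sigma_x$ norm of this difference is $O(N^{\sigma-(s-\eta)(1-\sigma/r)})$. This is summable over dyadic $N$ if $\eta$ is small and $r$ is large.

**Proof of (iii).** Fix $T,\lambda>0$. Let $E_K$ be the event that $u$ exists and is $K$-controlled on $[0,T]$ with $T<T^*$. These events increase to $\{T<T^*\}$. Put $\lambda'=\min(\lambda/3,1/(4K))$.

By (ii), $\|u^{(M)}-u\|_T\le\lambda'$ on $E_K$, outside a set whose probability tends to zero as $M\to\infty$.

Fix a large $M$. By (F1), outside a further set whose probability tends to zero as $n\to\infty$, the solution with data $f^n_M$ exists on $[0,T]$ and is within $\lambda'$ of $u^{(M)}$. It is then $2K$-controlled.

Lemma 3 applies to $f^n$ uniformly in $n$. Outside a further set of probability at most $1/M$, the solution with data $f^n$ therefore exists on $[0,T]$ and is within $2\lambda'+CM^{-\varepsilon}\le\lambda$ of $u$. Let $n\to\infty$, then $M\to\infty$, and then $K\to\infty$. ∎
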